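# Quantitative stratification from the entropy of the heat flow

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a short proof of the Cheeger–Naber quantitative stratification theorem for stationary harmonic maps and stationary currents. We run the heat flow from the uniform measure on a tube around the stratum and differentiate its entropy twice. The monotonicity formula bounds the resulting error by Fubini's theorem. There is no cone splitting, multiscale covering or induction. The proof gives the sharp exponent of Naber and Valtorta without a Reifenberg theorem. For harmonic maps it uses no compactness argument, and the constant is explicit and independent of the target.

## 1. Introduction

### Setting

Let $B_2(o)$ be a relatively compact ball in a Riemannian manifold $M^n$, with $|\sec|\le 1$ on $B_2(o)$ and $\operatorname{inj}(o)\ge1$. By [CGT] there is $\iota=\iota(n)\le 1/10$ such that $\operatorname{inj}>4\iota$ on $B_{3/2}(o)$. We write $T_rS$ for the open $r$-neighborhood of a set $S$. Unless stated otherwise, $c$ and $C$ are positive constants depending only on $n$.

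We consider two kinds of objects on $B_2(o)$.

* **Maps.** $f$ is a stationary harmonic map into $N$ with $\int|\nabla f|^2\le\Lambda$. The target $N$ is any properly embedded submanifold of a Euclidean space, for instance any compact manifold. We put $m=n-2$.
* **Varifolds.** $V$ is a stationary integral $m$-varifold of mass at most $\Lambda$. This includes the varifold of a stationary integral current.

The *blow-up at $(p,s)$* is the map $z\mapsto f(\exp_p(sz))$, or the image of $V$ under $s^{-1}\exp_p^{-1}$. In the second case $V$ is first restricted to a normal ball of radius at least $\iota$, whose choice plays no role.

A map or varifold on $\mathbb R^n$ is *$j$-symmetric* if it is invariant under dilations about $0$ and under translations along some $j$-dimensional subspace. As in [CN], the *distance* between maps $F$ and $h$ is the mean of $d_N(F,h)^2$ over $B_1$. For varifolds we fix a metric inducing weak-$*$ convergence.

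Let $S^k_{\eta,r,R}$ be the set of $p\in B_{5/4}(o)$ such that, for every $s\in[r,R]$, the blow-up at $(p,s)$ has distance at least $\eta$ from every $(k+1)$-symmetric object.

> **Theorem.** Let $0\le k<n$, $\eta>0$ and $0<r\le R\le\iota$. Then $S=S^k_{\eta,r,R}$ satisfies
> $$\operatorname{Vol}(T_rS)\le K\,(r/R)^{n-k}.$$
> For maps one can take $K=\exp\exp\big(C(1+\Lambda/\eta)\big)$. For varifolds $K=K(n,\Lambda,\eta)$, and also
> $$\|V\|(T_rS)\le C\Lambda K R^{k-n}\,r^{m-k}.$$

The Cheeger–Naber stratum $\mathcal S^k_{\eta,r}$ is defined using all scales in $[r,1]$. Thus $T_r\mathcal S^k_{\eta,r}\cap B_1(o)\subset T_rS^k_{\eta,r,\iota}$ for $r\le\iota$. The range $r>\iota$ is trivial, so for all $0<r<1$,
$$\operatorname{Vol}\big(T_r\mathcal S^k_{\eta,r}\cap B_1(o)\big)\le C(n,\Lambda,\eta)\,r^{n-k}. \tag{1}$$
For varifolds, the mass of this set is at most $C(n,\Lambda,\eta)r^{m-k}$. The main theorem of [CN] is these bounds with the exponents $n-k-\eta$ and $m-k-\eta$. Section 6 recovers the regularity theorems of [CN].

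### Previous proofs

Cheeger and Naber [CN] prove quantitative rigidity and cone splitting by compactness, and iterate the latter to obtain a covering lemma. They then sort points by their patterns of good and bad scales, cover each class inductively, and count the patterns. Focardi, Marchese and Spadaro [FMS] gave an axiomatic version of this argument.

The best known bound is (1), due to Naber and Valtorta [NV1, NV2]. Their proof combines an $L^2$ subspace approximation theorem, a discrete Reifenberg theorem and an inductive covering argument. They simplified the covering in [NV3]. The Reifenberg step was refined by Miśkiewicz [Mi] and by Edelen, Naber and Valtorta [ENV]. Naber and Valtorta also prove that the strata are rectifiable, which we do not address.

### What is new

The new ingredient is a volume criterion, Proposition 2. Its proof consists of one heat flow identity, one completion of a square and Fubini's theorem. It replaces the cone-splitting, covering and decomposition lemmas of [CN], and also the Reifenberg and covering arguments of [NV1–NV3].

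Sections 2 and 3 contain the whole proof for maps on Euclidean domains, the case treated in detail in [CN]. The only property of harmonic maps used there is the monotonicity formula. To my knowledge, the explicit, target-independent constant is also new.

Several ingredients come from earlier work.

* The formulas for the derivatives of entropy are those of de Bruijn and Bakry–Émery; see [St, BE, Vi].
* The functional $\Phi$ below is, up to sign and an explicit function of time, Ni's version of Perelman's entropy [Ni].
* The use of conditional variance under Gaussian noise to measure dimension appears in [WV].
* Pairing a covariance matrix with the energy tensor, as in (6), is the idea behind the $L^2$ approximation theorem of [NV1]. That theorem also uses a nondegeneracy property like (b) below.

## 2. The volume criterion

Matrices carry the Hilbert–Schmidt norm.

**Lemma 1.** Let $U\subset B_2\subset\mathbb R^n$ be open and nonempty. Let $X$ be uniformly distributed on $U$, and let $\xi$ be an independent standard Gaussian vector. Put
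$$\Gamma_s=s^{-2}\operatorname{Cov}(X\mid X+s\xi).$$
Then
$$\log|U|\le C-\int_0^1\mathbb E\,|\mathrm{Id}-\Gamma_s|^2\,\frac{ds}{s}.$$

For orientation, suppose $U$ is the $r$-tube around a $k$-disc and $r\ll s\ll1$. Then $\Gamma_s$ is typically close to the projection onto the plane of the disc, so $|\mathrm{Id}-\Gamma_s|^2\approx n-k$.

*Proof.* The density $u$ of $Y=X+\sqrt t\,\xi$ solves $\partial_tu=\frac12\Delta u$. Put $\varphi=\log u$. Differentiating $u(y)=(2\pi t)^{-n/2}\,\mathbb E\,e^{-|y-X|^2/2t}$ gives
$$\sqrt t\,\nabla\varphi(Y)=-\mathbb E[\xi\mid Y],\qquad t\,\nabla^2\varphi(Y)=\Gamma_{\sqrt t}-\mathrm{Id}. \tag{2}$$

Put $\psi=|\nabla\varphi|^2$, $H(t)=-\int u\varphi$ and $J(t)=\int u\psi$. Since $X$ is bounded, $u$ has Gaussian decay, and $\varphi$ and its derivatives grow at most polynomially, locally uniformly in $t>0$. We may therefore differentiate under the integral and integrate by parts. This gives $H'=J/2$.

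Next, $\partial_t\varphi=\frac12(\Delta\varphi+\psi)$ and $\frac12\Delta\psi=|\nabla^2\varphi|^2+\nabla\varphi\cdot\nabla\Delta\varphi$. Hence
$$J'=\int u\big(\partial_t\psi+\tfrac12\Delta\psi\big)=\int\Big(\operatorname{div}(u\nabla\psi)-u|\nabla^2\varphi|^2\Big)=-\int u|\nabla^2\varphi|^2 .$$
By (2), the function $\Phi=H-tJ/2$ therefore satisfies
$$\Phi'(t)=\frac1{2t}\,\mathbb E\,|\mathrm{Id}-\Gamma_{\sqrt t}|^2. \tag{3}$$

We have $H\ge\log|U|$ because $u\le1/|U|$, and $tJ\le\mathbb E|\xi|^2=n$ by (2). So $\Phi(t)\ge\log|U|-n/2$ for all $t>0$. At $t=1$ we have $-\varphi(y)\le C+(|y|+2)^2/2$, so $\Phi(1)\le H(1)\le C$. Integrate (3) over $(0,1)$ and put $t=s^2$. ∎

For a symmetric matrix $A$, write $A[v]=\langle Av,v\rangle$.

**Proposition 2.** Let $-1\le m\le n$, $\delta>0$ and $0<r\le R\le1$, and let $S\subset\mathbb R^n$ satisfy $T_rS\subset B_2$. Let $\mu$ be a Radon measure and $z\mapsto A_z$ a $\mu$-integrable field of positive semidefinite matrices. Assume:

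**(a)** For every $x\in T_rS$,
$$\int_{z\ne x}\frac{A_z[z-x]}{|z-x|^{m+2}}\,d\mu(z)\le\Lambda .$$

**(b)** For every $p\in S$ and $s\in[r,R]$, every $(k+1)$-dimensional subspace contains a unit vector $v$ with
$$\int_{B_s(p)}A_z[v]\,d\mu(z)\ge\delta s^m .$$

Then $|T_rS|\le Ce^{C\Lambda/\delta}(r/R)^{n-k}$.

*Proof.* We may assume $S\neq\emptyset$. Take $U=T_rS$ in Lemma 1. Fix $s\in[r,R]$ and let $Y=X+s\xi$. Define a ball and a matrix, both depending only on $Y$, by
$$D=B_{\operatorname{dist}(Y,S)+2s}(Y),\qquad Q=s^{-m}\int_DA_z\,d\mu(z).$$
Since $\operatorname{dist}(Y,S)\le s|\xi|+s$, there is $p\in S$ with
$$B_s(p)\subset D\subset B_{\kappa s}(X),\qquad\text{where }\kappa=2|\xi|+3. \tag{4}$$

By (b) and the first inclusion, $Q$ has at most $k$ eigenvalues smaller than $\delta$. So $Q\ge\delta P$ for some orthogonal projection $P$ of rank $n-k$. Expanding $|\mathrm{Id}-\Gamma_s-P|^2\ge0$ and using $\Gamma_s\ge0$, we get
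$$|\mathrm{Id}-\Gamma_s|^2\ \ge\ n-k-2\operatorname{tr}(P\Gamma_s)\ \ge\ n-k-\frac2\delta\operatorname{tr}(Q\Gamma_s). \tag{5}$$

The mean minimizes the expected value of a nonnegative quadratic form. Thus, for every $z$,
$$s^2\operatorname{tr}(A_z\Gamma_s)=\mathbb E\big[A_z[X-\mathbb E(X\mid Y)]\ \big|\ Y\big]\le\mathbb E\big[A_z[X-z]\ \big|\ Y\big]. \tag{6}$$
Integrate (6) over $z\in D$, take expectations, and use the second inclusion in (4). Then integrate in $s$. By Fubini's theorem and (a),
$$
\begin{aligned}
\int_r^R\mathbb E\operatorname{tr}(Q\Gamma_s)\,\frac{ds}s
&\le\mathbb E\int_{z\neq X} A_z[z-X]\int_{|z-X|/\kappa}^\infty\frac{ds}{s^{m+3}}\,d\mu(z)\\
&\le\frac{\mathbb E\,\kappa^{m+2}}{m+2}\,\Lambda\le C\Lambda .
\end{aligned}
$$
Lemma 1 and (5) now give $\log|U|\le C-(n-k)\log(R/r)+C\Lambda/\delta$. ∎

## 3. Harmonic maps on Euclidean domains

Let $M=\mathbb R^n$ and $o=0$. Take $\mu$ to be Lebesgue measure on $B_2$, and $A_z[v]=|v\cdot\nabla f(z)|^2$. The monotonicity formula [Pr] states that
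$$t^{2-n}\int_{B_t(x)}|\nabla f|^2-s^{2-n}\int_{B_s(x)}|\nabla f|^2=2\int_{B_t(x)\setminus B_s(x)}\frac{A_z[z-x]}{|z-x|^n}\,dz .$$
Put $t=1/2$ and let $s\to0$. Outside $B_{1/2}(x)$ the last integrand is at most $C|\nabla f|^2$. Hence
$$\int_{B_2}\frac{A_z[z-x]}{|z-x|^n}\,dz\le C\Lambda\qquad\text{for all }x\in B_{3/2}. \tag{7}$$
This is (a). Condition (b) will follow from a Poincaré inequality. We write $\nabla_L$ for the gradient along a subspace $L$.

**Lemma 3.** Let $F\in W^{1,2}(B_2;N)$ and let $L$ be a $(k+1)$-dimensional subspace. There is a $(k+1)$-symmetric map $h:\mathbb R^n\to N$ with
$$\int_{B_1}d_N(F,h)^2\le C\int_{B_2}\big(|z\cdot\nabla F|^2+|\nabla_LF|^2\big).$$

*Proof.* Write $z=(y,w)\in L^\perp\times L$. Below, $y$ ranges over the unit ball of $L^\perp$, and $w,b$ range over the unit ball of $L$. The product of these two balls lies between $B_1$ and $B_2$.

Along almost every segment used below, $F$ is an absolutely continuous curve in $N$, and its length bounds the distance between its endpoints. The usual proof of the Poincaré inequality by segments therefore gives, for almost every $y$,
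$$\iint d_N\big(F(y,w),F(y,b)\big)^2\,dw\,db\le C\int|\nabla_LF(y,w)|^2\,dw .$$
If $L=\mathbb R^n$, we are done with $h\equiv F(b)$ for a suitable $b$.

Otherwise let $d=\dim L^\perp$. Integration by parts and Cauchy–Schwarz give Hardy's inequality
$$\int_0^1\ell^2\,\tau^{d-1}d\tau\le\frac4{d^2}\int_0^1|\tau\ell'|^2\,\tau^{d-1}d\tau\qquad\text{when }\ell(1)=0.$$
For each unit vector $\omega\in L^\perp$, apply it to the length $\ell(\tau)$ of the curve $t\mapsto F(t\omega,b)$, $\tau\le t\le1$. For almost every $b$ this gives
$$\int d_N\big(F(y,b),F(y/|y|,b)\big)^2\,dy\le4\int|y\cdot\nabla F(y,b)|^2\,dy .$$

Integrate the Poincaré estimate in $y$ and the last estimate in $b$. Since $|y\cdot\nabla F|\le|z\cdot\nabla F|+|\nabla_LF|$, the maps $h_b(y,w)=F(y/|y|,b)$ satisfy the required bound on average over $b$. Choose one that satisfies it, and give it a fixed value on the null set where it is undefined. ∎

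**Lemma 4.** Let $F\in W^{1,2}(B_R;N)$ satisfy $\int_{B_R}|z\cdot\nabla F|^2|z|^{-n}\le\Lambda$. Suppose that, for all $\sigma\in[r,R]$, the map $F(\sigma\,\cdot)$ has distance at least $\eta$ from every $(k+1)$-symmetric map. Put $\theta=\frac12e^{-C_0\Lambda/\eta}$, with $C_0=C_0(n)$ large. Then for every $(k+1)$-dimensional subspace $L$,
$$\int_{B_s}|\nabla_LF|^2\ge c\,\eta\,\theta^ns^{n-2}\qquad\text{whenever }r/\theta\le s\le R .$$

*Proof.* For $\sigma\in[\theta s,s/2]$, Lemma 3 applied to $F(\sigma\,\cdot)$ gives
$$\eta\le C\sigma^{-n}\int_{B_{2\sigma}}|z\cdot\nabla F|^2+C\theta^{-n}s^{2-n}\int_{B_s}|\nabla_LF|^2 .$$
Average over this interval with respect to $d\sigma/\sigma$, which has total mass $C_0\Lambda/\eta$. By Fubini's theorem the first term has integral at most $C\Lambda$. Its average is therefore at most $\eta/2$ if $C_0$ is large. ∎

**Proof of the Theorem for maps, $M=\mathbb R^n$.** By (7), Lemma 4 applies to $f(p+\cdot)$ for every $p\in S$, with $C\Lambda$ in place of $\Lambda$. So (b) holds on $[r/\theta,R]$, with
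$$\theta=\tfrac12e^{-C\Lambda/\eta},\qquad\delta=c\,\eta\,\theta^n.$$
If $r/\theta\le R$, then $T_{r/\theta}S\subset B_{3/2}$, and Proposition 2 gives
$$|T_rS|\le|T_{r/\theta}S|\le C\theta^{-n}e^{C\Lambda/\delta}(r/R)^{n-k}.$$
If $r/\theta>R$, the same bound for $|T_rS|$ follows from $T_rS\subset B_2$. Finally, $C\theta^{-n}e^{C\Lambda/\delta}\le\exp\exp(C(1+\Lambda/\eta))$. ∎

## 4. Curved domains

For maps, let $\mu$ be Riemannian volume and $A[v]=|df(v)|^2$. For varifolds, let $\mu=\|V\|$ and let $A_z[v]$ be the squared distance from $v$ to the tangent plane of $V$ at $z$.

Fix $x\in B_{3/2}(o)$. Put $\rho=d(x,\cdot)$, and let $E(s)$ be the energy or mass in $B_s(x)$. The monotonicity formula [Pr, Al, Si] comes from testing stationarity with radial cutoffs of $\rho\nabla\rho$. By Hessian comparison, $\nabla(\rho\nabla\rho)=\mathrm{Id}+O(\rho^2)$. The formula thus reads, in the sense of distributions on $(0,4\iota)$,
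$$\frac d{ds}\Big(e^{Cs^2}s^{-m}E(s)\Big)\ge s^{-m}\frac d{ds}\int_{B_s(x)}A[\nabla\rho]\,d\mu .$$
Consequently, for $s\le2\iota$,
$$E(s)\le C\Lambda s^m,\qquad\int_{B_\iota(x)}\rho^{-m}A[\nabla\rho]\,d\mu\le C\Lambda . \tag{8}$$
In both cases $\int_{B_s(x)}\operatorname{tr}A\,d\mu\le nE(s)$.

**Lemma 5.** Let $S\subset B_{5/4}(o)$ and $0<r\le R\le\iota$. Suppose that (b) holds at each $p\in S$ in normal coordinates centered at $p$. Then
$$\operatorname{Vol}(T_rS)\le Ce^{C\Lambda/\delta}(r/R)^{n-k}.$$

*Proof.* By [JK], there is $a=a(n)<\iota/100$ such that every point of $B_{5/4}(o)$ is the origin of a harmonic coordinate ball $\{|z|<20a\}$ on which
$$\tfrac12\mathrm{Id}\le g\le2\,\mathrm{Id},\qquad\|g\|_{C^{1,1/2}}\le C.$$
At most $C$ of the sets $\{|z|<a\}$ are needed to cover $B_{5/4}(o)$. So we may assume $S\subset\{|z|<a\}$ in one chart. Restrict $\mu$ to $\{|z|<3a\}$.

By the Jacobi equation, $D\exp_x(w)$ differs from parallel transport by $O(|w|^2)$. The Christoffel symbols are bounded, so in the chart
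$$D\exp_x(w)=\mathrm{Id}+O(|w|). \tag{9}$$

*Condition (a).* Let $|x|,|z|<3a$ and $z=\exp_xw$. By (9),
$$\rho\nabla\rho=D\exp_x(w)w=z-x+O(\rho^2).$$
Hence
$$\frac{A_z[z-x]}{|z-x|^{m+2}}\le C\rho^{-m}A_z[\nabla\rho]+C\rho^{2-m}\operatorname{tr}A_z .$$
By (8), both terms have integral at most $C\Lambda$. For the second, sum over dyadic annuli.

*Condition (b).* Let $v$ be a unit vector at $p\in S$. By (9), its constant extension in normal coordinates equals $v+O(s)$ in the chart, on $B_s(p)$. So the hypothesis and (8) give
$$\delta s^m\le2\int_{|z-p|<2s}A_z[v]\,d\mu+C\Lambda s^{m+2}\qquad\text{for } r\le s\le\min(R,a).$$
Put $R'=cR/(1+\Lambda/\delta)$, with $c$ small. Then $R'\le a$, and the last term is at most $\delta s^m/2$ for $s\le R'$. Thus (b) holds in the chart on $[2r,2R']$, with $c\delta$ in place of $\delta$.

The Riemannian $r$-tube lies in the Euclidean $2r$-tube. So Proposition 2 gives $\operatorname{Vol}(T_rS)\le Ce^{C\Lambda/\delta}(r/R')^{n-k}$ when $r\le R'$. This bound is trivial when $r>R'$. Finally, absorb the factor $(1+\Lambda/\delta)^{n-k}$ into the exponential. ∎

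**Proof of the Theorem for maps.** By (8), Lemma 4 applies to $F=f\circ\exp_p$ for every $p\in S$. Conclude as in Section 3, using Lemma 5 in place of Proposition 2. ∎

## 5. Stationary varifolds and currents

Only (b) remains to be checked. The distance between varifolds is specified only through its topology, so here we use compactness.

**Lemma 6.** There is $\delta=\delta(n,\Lambda,\eta)\in(0,1)$ such that (b) holds in normal coordinates at every $p\in S^k_{\eta,r,R}$, for $r/\delta\le s\le R$.

*Proof.* Otherwise, for each $i\ge2$ there is a counterexample with $\delta_i=i^{-2i(m+1)}$. Denote its point, scale and subspace by $p_i,s_i,L_i$.

Consider the $i$ scales $\sigma=i^{-2j-1}s_i$ with $0\le j<i$. They lie in $[r_i,R_i]$, and the annuli $\{\sigma/i\le\rho<i\sigma\}$ about $p_i$ are disjoint. By (8), one of these annuli, with $\sigma=\sigma_i$, satisfies
$$\int_{\{\sigma_i/i\le\rho<i\sigma_i\}}\rho^{-m}A[\nabla\rho]\,d\mu\le\frac{C\Lambda}i . \tag{10}$$
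The failure of (b) gives, for every unit vector $v\in L_i$,
$$\sigma_i^{-m}\int_{B_{i\sigma_i}(p_i)}A[v]\,d\mu\le\delta_i(s_i/\sigma_i)^m\longrightarrow0. \tag{11}$$

By (8), the blow-ups at $(p_i,\sigma_i)$ have locally bounded mass. Along a subsequence they converge to a varifold $W$ on $\mathbb R^n$, and $L_i\to L$.

The varifold $W$ is stationary. To see this, take harmonic coordinates at $p_i$, adjusted linearly to agree with the normal coordinates to first order, and rescale by $\sigma_i\to0$. The metrics converge in $C^1_{\rm loc}$ to the Euclidean metric. By (9), the transition maps to normal coordinates converge in $C^1_{\rm loc}$ to the identity. So the first variation identity passes to the limit.

Monotonicity and integrality give $\mu(B_s(x))\ge cs^m$ at points of the support, and this bound also passes to the limit. A stationary varifold with positive density almost everywhere is rectifiable, by Allard's theorem [Al, §5.5]. So $W$ is rectifiable, and is determined by its weight $\|W\|$.

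By (10) and (11), the tangent plane of $W$ at almost every $z$ contains both $z$ and $L$. Test stationarity with $\zeta v$ and $\zeta z$, where $v\in L$ and $\zeta\in C^1_c(\mathbb R^n)$. We obtain
$$\int v\cdot\nabla\zeta\,d\|W\|=0,\qquad\int(m\zeta+z\cdot\nabla\zeta)\,d\|W\|=0 .$$
Thus $\|W\|$ is invariant along $L$ and homogeneous of degree $m$. Hence $W$ is $(k+1)$-symmetric. But each blow-up has distance at least $\eta$ from every such varifold, a contradiction. ∎

**Proof of the Theorem for varifolds.** If $r/\delta\le R$, apply Lemmas 6 and 5, the latter with $r/\delta$ in place of $r$. If $r/\delta>R$, the volume bound is trivial.

For the mass bound, take a maximal $r$-separated subset of $S$. It has at most $Cr^{-n}\operatorname{Vol}(T_rS)$ points. The balls of radius $2r$ about them cover $T_rS$, and each has mass at most $C\Lambda r^m$ by (8). ∎

This completes the proof of the Theorem.

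## 6. The regularity theorems

For completeness we deduce the regularity results of [CN], with the sharp exponents of [NV1, NV2]. The deduction follows [CN] and uses only the classical regularity theory of minimizers.

For a map, the regularity scale $r_f(p)$ is the supremum of those $r$ for which $f$ is $C^2$ on $B_r(p)$ with $r|\nabla f|+r^2|\nabla^2f|\le1$ there. For a current $I$ and $p\in\operatorname{spt}I$, the scale $r^\nu_I(p)$ is the supremum of those $r$ for which $I$ is, in $B_r(p)$, a union of at most $\nu$ submanifolds of class $C^2$ with $r|\mathrm{II}|\le1$. In both cases the scale is $0$ if there is no such $r$.

For compact $N$, let $q$ be an integer such that minimizing maps from domains in $\mathbb R^n$ to $N$ have singular sets of dimension at most $n-q$, empty if $n<q$. By [SU], one can always take $q=3$. One can take $q=j+2$ if, for $2\le\ell\le j$, no nonconstant smooth map $S^\ell\to N$ has a minimizing homogeneous extension. For minimizing hypersurfaces, the corresponding value is $q=8$, by the theorems of Simons and Federer [Si, §37].

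**Corollary 7.** Let $0<r<1$.

1. If $N$ is compact and $f$ is minimizing with energy at most $\Lambda$, then
$$\operatorname{Vol}\big(T_r\{r_f\le r\}\cap B_1(o)\big)\le C(n,N,\Lambda)\,r^q .$$
2. Let $I$ be a minimizing integral $(n-1)$-current with no boundary in $B_2(o)$ and mass at most $\Lambda$. For some $\nu=\nu(n,\Lambda)$, the set $T_r\{r_I^\nu\le r\}\cap B_1(o)$ has volume at most $C(n,\Lambda)r^8$ and mass at most $C(n,\Lambda)r^7$.

*Proof.* We use three classical facts [SU, Lu, Si]. The first two concern minimizers for metrics converging to the Euclidean metric in $C^{1,1/2}_{\rm loc}$, as happens in rescaled harmonic coordinates.

* Minimizers of locally bounded energy or mass subconverge to a minimizer. The convergence is strong in $W^{1,2}_{\rm loc}$ for maps. For currents it holds both as currents and as varifolds.
* For maps, and for boundaries of sets, the convergence is $C^2$ near regular points of the limit. This is Schoen–Uhlenbeck or De Giorgi regularity, together with Schauder estimates.
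* In a ball, a minimizing current of codimension one without boundary is a sum of minimizing boundaries of sets, and their masses add.

By the density bounds, at most $C\Lambda$ of these boundaries meet the unit ball of any blow-up at a small scale. This fixes $\nu$. If $n<q$, all blow-up limits are regular, and the three facts bound the regularity scale uniformly from below. So assume $n\ge q$.

We claim that there is $\varepsilon\in(0,\iota)$ with the following property. If $p\in B_{5/4}(o)$, $\sigma\le\varepsilon$, and the blow-up at $(p,\sigma)$ is within $\varepsilon$ of an $(n-q+1)$-symmetric object, then the regularity scale at $p$ exceeds $\sigma/2$.

If not, take counterexamples with $\varepsilon\to0$. Their blow-ups subconverge to a minimizer which, on $B_1$, is homogeneous and invariant along a subspace $L$ of dimension $n-q+1$. If the origin were singular, all of $L\cap B_1$ would be singular, contradicting the choice of $q$. So the origin is regular. By homogeneity, the limit on $B_1$ is a constant map or a multiple of a hyperplane.

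The maps, or the at most $\nu$ boundaries, therefore converge in $C^2$ on $B_{3/4}$ to a constant or to the hyperplane. The regularity scale then eventually exceeds $\sigma/2$. This contradiction proves the claim.

For $2r\le\varepsilon$, the claim shows that every point of $B_{5/4}(o)$ with regularity scale at most $r$ lies in $S^{n-q}_{\varepsilon,2r,\varepsilon}$. Apply the Theorem. For $2r>\varepsilon$ the bounds are trivial. ∎

Summing over dyadic $r$ gives the integral estimates of [CN]:
$$\int_{B_1(o)}\big(|\nabla f|^p+|\nabla^2f|^{p/2}\big)\le2\int_{B_1(o)}r_f^{-p}\le C(n,N,\Lambda,p)\qquad(0<p<q),$$
$$\int_{B_1(o)}|\mathrm{II}|^p\,d\|I\|\le\int_{B_1(o)}(r_I^\nu)^{-p}\,d\|I\|\le C(n,\Lambda,p)\qquad(0<p<7).$$

*Remark.* For targets without minimizing spheres up to dimension $j$, the arXiv version of [CN] prints the volume exponent $3+j-\eta$. The corollary stated there, and the example $x/|x|$, show that $2+j-\eta$ is intended.
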